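\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo,algorithm,algpseudocode,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ent}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\REL}{\mathrm{REL}}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\KL}{KL}

\title{Determinant Maximization via Splitting of Matroid Polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In determinant maximization, we are given vectors $v_1,\dots,v_n\in\Q^d$ and a matroid of rank $r$, and we seek a basis $B$ that maximizes the product of the $m=\min\{r,d\}$ largest eigenvalues of $\sum_{i\in B}v_iv_i^\top$. Brown, Laddha, Pittu, Singh and Tetali gave an $r^{O(r)}$-approximation for $r\le d$. The best factor known so far is essentially $e^{2m}$.

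We give a randomized polynomial-time $e^{13m/12+\eps}$-approximation for every matroid and every rank. We also prove that an $(e-\eps)^d$-approximation is NP-hard, already for a cardinality constraint with $r=d$. Hence Nikolov's algorithm for that case has the optimal base. For general matroids, the best base lies between $e>2.71$ and $e^{13/12}<2.96$. The algorithm walks through the matroid base polytope. Whenever a rank constraint becomes tight, it deletes from the determinantal polynomial all monomials that violate the resulting equation.
\end{abstract}

\section{Introduction}

An instance of determinant maximization consists of vectors $v_1,\dots,v_n\in\Q^d$ and a matroid $\M$ on $[n]$ of rank $r$, given by an independence oracle. For $S\subseteq[n]$, write $X_S=\sum_{i\in S}v_iv_i^\top$. When $r\ge d$, the goal is a basis $B$ maximizing $\det(X_B)$. When $r\le d$, the objective is $\sym_r(X_B)$, the $r$-th elementary symmetric function of the eigenvalues. We write $m=\min\{r,d\}$ and denote the optimum by $\OPT$. We assume $\OPT>0$, which can be tested by matroid intersection.

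\paragraph{Applications.} The problem contains the largest simplex problem~\cite{Nik15}, $D$-optimal design~\cite{SX18}, and the search for the most likely set of a determinantal point process. Under a partition constraint it contains Nash social welfare with additive valuations. See \cite{BLPST22,MNST20} for these and other uses.

Brown, Laddha, Pittu, Singh and Tetali~\cite{BLPST22} obtained an $r^{O(r)}$-approximation for $r\le d$ from matroid intersection. Simply exponential factors for general matroids are very recent. Bansal, Li, Singh and Xu~\cite{BLSX26} gave a deterministic $e^{14d+\eps}$-approximation and noted a randomized $e^{2d+o(d)}$-approximation. Laddha~\cite{Lad26} gave a randomized $e^{2d+\eps}$-approximation. The known hardness results exclude a factor $c^d$ only for some constant $c>1$~\cite{CM13,DEFM15}. This leaves the base of the exponential undetermined, even under a cardinality constraint.

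\subsection{Our Results and Contributions}

Our first result lowers the base from $e^2>7.38$ to $e^{13/12}<2.96$.

\begin{theorem}\label{thm:main}
There is a randomized algorithm which, given $v_1,\dots,v_n\in\Q^d$, a matroid $\M$ of rank $r\ge d$ and $\eps>0$, runs in time polynomial in the input length and $1/\eps$, and with probability at least $3/4$ returns a basis $B$ with
\[\det(X_B)\ge e^{-13d/12-\eps}\cdot\OPT .\]
\end{theorem}

\textbf{Result for $r\le d$.} For small rank, the exponent depends on $r$ alone.

\begin{theorem}\label{thm:small}
For matroids of rank $r\le d$, with the same running time and success probability, one can find a basis $B$ with $\sym_r(X_B)\ge e^{-13r/12-\eps}\cdot\OPT$.
\end{theorem}

Both guarantees hold against the convex relaxation of~\cite{MNST20}, whose integrality gap is therefore at most $e^{13m/12}$. The running time relies on the recent counting algorithm of Chen and Liu~\cite{CL26}. The bound on the gap does not.

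\textbf{Hardness.} The constant $13/12$ cannot be brought below $1$.

\begin{theorem}\label{thm:hard}
For every $\eps>0$ it is NP-hard to distinguish, given unit vectors in $\Q^d$, between the following cases:
\begin{enumerate}
\item some $d$ of them are orthonormal;
\item every set $S$ of $d$ of them has $\det(X_S)\le e^{-(1-\eps)d}$.
\end{enumerate}
\end{theorem}

This matches Nikolov's $e^{d+o(d)}$-approximation for a cardinality constraint~\cite{Nik15}. It also determines the optimal base for matroids given by a rational representation (Remark~\ref{rem:linear}). For arbitrary matroids we do not reach the factor $e^{m}$. Removing the remaining factor $e^{m/12}$ is left open.

\textbf{Technical Overview.} Let $r\le d$. The objective values are the coefficients of a stable polynomial $p$, and the relaxation evaluates a capacity of $p$ at a point $x$ of the base polytope. The tight rank constraints at $x$ partition the ground set into blocks. As in pipage rounding~\cite{AS04} and in~\cite{BLSX26}, we move $x$ along segments on which a potential is convex. The difficulty is to find such a segment that respects all tight constraints.

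We remove this difficulty by changing the polynomial. When a block splits, we delete every monomial that takes the wrong number of elements from one of the two new blocks. Every distribution on the remaining monomials then respects the tight constraints. So we can take the optimal distribution and vary the probability of a single \emph{active} element.

This process has two costs. The deletions lose capacity, and by an inequality of Gurvits these losses telescope to $r^r/r!\le e^r$. The moves lose up to another factor $e$ per selected element. Our main point is that the two costs nearly coincide. The loss from moving the active element is recorded as a credit in the potential. The credit is repaid when the element becomes integral, because splitting off an integral coordinate costs nothing. The accounts fail to balance only when the block of a fractional active element splits. An interlacing argument bounds this error by $O(1/k)$ for a block of rank $k$, and these errors sum to less than $r/12$.

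For $r>d$ we cannot afford a loss proportional to $r$. We separate the elements that contribute little to the determinant, and round them first by a different argument.

The hardness proof starts from Feige's set systems~\cite{Fei98}. Each set becomes a pseudorandom orthonormal basis of a coordinate subspace. An exact cover gives an orthonormal basis of the whole space. If instead the sets cover no better than random sets, then every choice of vectors has, up to $e^{\eps d}$, at most the determinant $e^{-d}$ of random unit vectors.

\subsection{Related Work}

\textbf{Cardinality Constraints.} The factor $e^{r+o(r)}$ for $r\le d$ is due to Nikolov~\cite{Nik15}, and the factor $e^d$ for $r\ge d$ to Singh and Xie~\cite{SX18}. Exponential hardness was proved in~\cite{CM13,DEFM15}.

\textbf{Matroid Constraints.} Capacity relaxations were used to estimate the optimum in~\cite{NS16,AO17,AOV21,MNST20}. The method of~\cite{BLPST22} was extended to $r>d$ in~\cite{BLPS22}. The first $e^{O(d)}$-approximations, for partition matroids, are due to Sun and Vondr\'ak~\cite{SV26} and to Bansal and Xu~\cite{BX26}.

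The closest works are~\cite{BLSX26} and~\cite{Lad26}. The former rounds the same relaxation with an entropic potential, but keeps the polynomial fixed and finds directions by counting dimensions. The latter rounds with one log-concave distribution on bases. In Section~\ref{sec:large} we use its rebalancing step, and we treat the light elements by a variant of its argument.

\section{Algorithm for Rank $r\le d$}\label{sec:small}

We describe the algorithm with exact computations here and in Section~\ref{sec:large}. Appendix~\ref{app:impl} gives the polynomial-time implementation.

\subsection{Polynomials and the Relaxation}

All polynomials have nonnegative coefficients, and $g_S$ is the coefficient of $y^S$ in $g$. We write $\Ent$ for entropy, $h$ for binary entropy, and $\KL(s\|t)$ for binary relative entropy. The logarithmic capacity of $g$ is
\[\Lambda_g(x)=\inf_{y>0}\log\frac{g(y)}{y^x}.\]
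For multiaffine $g$, convex duality gives
\begin{equation}\label{eq:dual}
\Lambda_g(x)=\max\bigl\{\E_{S\sim\nu}\log g_S+\Ent(\nu)\;:\;\E_{S\sim\nu}\one_S=x\bigr\}.
\end{equation}
This is finite exactly on the Newton polytope of $g$.

A polynomial is \emph{stable} if it is zero or has no root with all coordinates in the open upper half-plane. It is \emph{completely log-concave} if it and all its iterated derivatives in nonnegative directions are zero or log-concave on the positive orthant. It is \emph{Lorentzian} if it is also homogeneous. We use the following standard facts~\cite{BBL09,AOV21,BH20}.
\begin{itemize}
\item The polynomial $\det(\sum_i y_iA_i)$ is stable for positive semidefinite $A_i$. Stability is preserved by homogenization and by setting a variable to a real value. If $g$ is stable, homogeneous and multiaffine, then so is $y^{[n]}g(1/y)$.
\item Homogeneous stable polynomials and basis generating polynomials of matroids are Lorentzian. The support of a nonzero multiaffine Lorentzian polynomial is the set of bases of a matroid.
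\item Stable polynomials and Lorentzian polynomials are each closed under products, differentiation, and substitution of nonnegative linear forms. Hence they are closed under extracting the coefficient of a power of a variable.
\item If $\sum_jf_ju^{k-j}z^j$ is Lorentzian, then $f_j/\binom kj$ is log-concave with no internal zeros.
\end{itemize}

Let $p(y)=\sym_m(\sum_iy_iv_iv_i^\top)$. This polynomial is multiaffine, homogeneous of degree $m$ and stable. The value of a basis $B$ is $p(\one_B)$, which equals $p_B$ if $r\le d$. With $P(\M)$ the base polytope, the relaxation of~\cite{MNST20} can be written as
\begin{equation}\label{eq:rel}
\REL=\max\Bigl\{\Lambda_p(\alpha)+\sum_j\alpha_j\log x_j\;:\;x\in P(\M),\ 0\le\alpha\le x\Bigr\}.
\end{equation}
The objective equals $\inf_\theta\{\log p(xe^\theta)-\langle\theta,\alpha\rangle\}$, so it is concave. To see that $\REL\ge\log\OPT$, take an optimal basis $B$, let $x=\one_B$, and use $\nu(S)\propto p_S$ on $S\subseteq B$ in~\eqref{eq:dual}. If $r\le d$, a finite value forces $\alpha=x$.

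\subsection{Algorithm}

Fix a multiaffine Lorentzian polynomial $g$ whose degree is the rank of $\M$. For Theorem~\ref{thm:small} we take $g=p$.

\begin{definition}[State]
A state consists of a partition $\pi$ of the ground set into \emph{blocks}, a matroid $\M_C$ of rank $k_C$ on each block $C$, and a point $x\in P(\M_\pi)$, where $\M_\pi=\bigoplus_C\M_C$. Every basis of $\M_\pi$ must be a basis of $\M$. At most one element is marked \emph{active}. We let $g_\pi$ be the sum of the terms $g_Sy^S$ with $|S\cap C|=k_C$ for all $C$.
\end{definition}

\begin{definition}[Split]
A \emph{tight set} is a nonempty proper subset $U$ of a block $C$ with $x(U)=\rk_{\M_C}(U)$. Splitting along $U$ replaces $C$ by the blocks $U$ and $C\setminus U$, with matroids $\M_C|U$ and $\M_C/U$. The point $x$ is unchanged, and the result is again a state.
\end{definition}

For integers $k\ge1$ and $t\in[0,1]$, put
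\begin{gather*}
\omega_k=\log\frac{k^k}{k!},\qquad c_k=\omega_k-\omega_{k-1}=(k-1)\log\frac k{k-1},\qquad W_k=\omega_k+\frac1{12}\Bigl(k-\frac1k\Bigr),\\
\rho_k(t)=(1-t)\log(1-t)-(k-t)\log(1-t/k),
\end{gather*}
with $\omega_0=W_0=\rho_0=c_1=0$. Note that $c_k\le1$, $W_k\le13k/12$, $W_1=0$ and $\rho_1=0$. Also $\rho_k(t)\ge0$, since it is the relative entropy of a Bernoulli variable of mean $t$ with respect to $\mathrm{Bin}(k,t/k)$.

\begin{definition}[Potential]
If the active element $i$ lies in a block of rank $k$, the potential is
\[\Phi=\Lambda_{g_\pi}(x)+\sum_jx_j\log x_j-\sum_{C\in\pi}W_{k_C}+\rho_k(x_i).\]
If there is no active element, the last term is omitted. We only consider states with finite potential.
\end{definition}

\begin{algorithm}[H]
\caption{Rounding a state}\label{alg:round}
\begin{algorithmic}
\While{some block has at least two elements}
\If{no block of size at least two contains an active element}
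\State Make an element of such a block the only active element
\EndIf
\If{there is no tight set}
\State Move $x$ as in Lemma~\ref{lem:move}
\EndIf
\State Split along a tight set
\EndWhile
\State Return the basis $B$ with $x=\one_B$
\end{algorithmic}
\end{algorithm}

\begin{lemma}[Move]\label{lem:move}
Suppose there is no tight set and the block of the active element has size at least two. Then $x$ can be moved within $P(\M_\pi)$ to a point that has a tight set, without decreasing $\Phi$.
\end{lemma}

\begin{proof}
Let $i$ be active, let $C$ be its block, and put $k=k_C$ and $t=x_i$. We have $0<t<1$, since otherwise $C-i$ or $\{i\}$ is tight. Let $\nu$ attain $\Lambda_{g_\pi}(x)$ in~\eqref{eq:dual}. Let $\nu^1,\nu^0$ be $\nu$ conditioned on $i\in S$ and on $i\notin S$, with means $x^1,x^0$. Put $x(s)=sx^1+(1-s)x^0$. Then $x(t)=x$, the $i$-th coordinate of $x(s)$ is $s$, and all block sums are independent of $s$.

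The distributions $\nu^0,\nu^1$ have disjoint supports. Using their mixture in~\eqref{eq:dual} bounds $\Lambda_{g_\pi}(x(s))$ below by an affine function of $s$ plus $h(s)$, with equality at $s=t$. Now
\[h(s)+s\log s+\rho_k(s)=-(k-s)\log(1-s/k),\qquad \sum_{j\in C-i}x_j(s)=k-s.\]
So on $[0,1]$ the potential at $x(s)$ is at least
\[\ell(s)=(\text{affine in }s)+\sum_{j\in C-i}x_j(s)\log\frac{x_j(s)}{k-s}+\sum_{j\notin C}x_j(s)\log x_j(s),\]
with equality at $s=t$. The function $\ell$ is convex. Hence $\ell\ge\ell(t)$ at one endpoint of the interval $\{s\in[0,1]:x(s)\in P(\M_\pi)\}$. At that endpoint either $s\in\{0,1\}$ or a rank inequality holds with equality. In both cases there is a tight set.
\end{proof}

\begin{lemma}[Split]\label{lem:split}
Splitting a block that has no active element does not decrease $\Phi$. If $g$ is stable, then no split decreases $\Phi$.
\end{lemma}

We prove Lemma~\ref{lem:split} in Section~\ref{sec:split}.

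\begin{corollary}\label{cor:round}
If $g$ is stable, then Algorithm~\ref{alg:round}, started at a state of potential $\Phi$, returns a basis $B$ of $\M$ with $\log g_B\ge\Phi$ after fewer than $n$ iterations.
\end{corollary}

\begin{proof}
Each iteration adds a block. Choosing a new active element replaces a term equal to zero by a nonnegative term. So the potential never decreases. At the end all blocks are singletons, $x=\one_B$, and the potential is $\log g_B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:small}]
Start with one block and an optimal solution $x$ of~\eqref{eq:rel}. The potential is $\REL-W_r\ge\REL-13r/12$. Apply Corollary~\ref{cor:round}.
\end{proof}

\subsection{Splitting and Capacity}\label{sec:split}

Throughout this subsection, $k=a+b$ and $\Omega=\omega_k-\omega_a-\omega_b$. The first lemma is the bivariate form of Gurvits' inequality~\cite{Gur08}; see also~\cite{BLP23}.

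\begin{lemma}\label{lem:binomial}
If $f=\sum_jf_ju^{k-j}z^j$ is Lorentzian, then $\log f_b\ge\Lambda_f(a,b)-\Omega$.
\end{lemma}

\begin{proof}
The claim is an equality if $ab=0$. If $f_b=0$, the support lies on one side of $b$, so $\Lambda_f(a,b)=-\infty$. Otherwise let $\log\tau$ be a supergradient at $b$ of the concave sequence $\log(f_j/\binom kj)$. Then
\begin{equation}\label{eq:tangent}
f(u,z)\le f_b\binom kb^{-1}\tau^{-b}(u+\tau z)^k .
\end{equation}
Evaluate this at $u=a$ and $z=b/\tau$.
\end{proof}

The next lemma is the main estimate. It compares the loss in a split with the change in the credit of the active element.

\begin{lemma}\label{lem:active}
Let $f(w,u,z)=f_0(u,z)+wf_1(u,z)$ be stable and homogeneous of degree $k$, and let $a,b\ge1$. Let $\hat f(w,u)$ be the coefficient of $z^b$ in $f$. For every $t\in[0,1]$,
\[\Lambda_{\hat f}(t,a-t)+\rho_a(t)\ \ge\ \Lambda_f(t,a-t,b)+\rho_k(t)-\Omega-(c_{k+b}-c_k).\]
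\end{lemma}

\begin{proof}
If $f_1=0$, the claim is trivial for $t>0$ and follows from Lemma~\ref{lem:binomial} for $t=0$. Otherwise write $\hat f=\gamma_0u^a+\gamma_1wu^{a-1}$. We may assume that $\gamma_0$ and all coefficients of $f_1$ are positive. Indeed, $f(w+\eta u,u+\eta z,z+\eta u)$ has this property and dominates $f$ coefficientwise, and we can let $\eta\to0$ in the first formula below.

Set $u=1$ and regard $f_0,f_1$ as polynomials in $z$. Minimizing over $w$ gives
\begin{equation}\label{eq:caps}
\Lambda_{\hat f}(t,a-t)=h(t)+\log(\gamma_0^{1-t}\gamma_1^t),\qquad
\Lambda_f(t,a-t,b)=h(t)+\inf_{z>0}\log\frac{f_0(z)^{1-t}f_1(z)^t}{z^b}.
\end{equation}

\emph{Step 1: bounding $f_0$ by $f_1$.} By stability, $f_1$ is real-rooted and $R=f_0/f_1$ has nonnegative imaginary part on the upper half-plane. Such a rational function grows at most linearly, with nonnegative slope, and has simple real poles with negative residues. Here the poles are negative and $R(0)\ge0$. Hence $R$ is a nonnegative combination of the functions
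\[1,\qquad z,\qquad \frac z{z+\sigma}\quad\text{where }\sigma>0\text{ and }f_1(-\sigma)=0.\]
Let $\zeta=[z^{b-1}]f_1/[z^b]f_1$. We claim that each of these functions $\varphi$ satisfies $[z^b](\varphi f_1)\ge\varphi(\zeta)\gamma_1$. For $1$ and $z$ this is an equality. For the third, write $f_1=(z+\sigma)\sum_j\beta_jz^j$. The claim reads
\[\beta_{b-1}\ge\frac{\zeta}{\zeta+\sigma}(\beta_{b-1}+\sigma\beta_b),\quad\text{that is,}\quad
\beta_{b-1}\ge\zeta\beta_b=\frac{\beta_{b-2}+\sigma\beta_{b-1}}{\beta_{b-1}+\sigma\beta_b}\,\beta_b .\]
This follows from Newton's inequality $\beta_{b-2}\beta_b\le\beta_{b-1}^2$.

Summing the claim over the terms of $R$ gives $\gamma_0\ge R(\zeta)\gamma_1$. Also $R(\kappa\zeta)\le\kappa R(\zeta)$ for $\kappa\ge1$. Thus
\begin{equation}\label{eq:interlace}
f_0(\kappa\zeta)\le\kappa\,\frac{\gamma_0}{\gamma_1}\,f_1(\kappa\zeta)\qquad(\kappa\ge1).
\end{equation}

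\emph{Step 2: bounding $f_1$.} The normalized coefficients of $f_1$ at positions $b$ and $b-1$ have ratio $\tau=b/(a\zeta)$. So~\eqref{eq:tangent} applies to $f_1$ with this $\tau$ and with degree $k-1$. Take $z=\kappa\zeta$ in~\eqref{eq:caps} and put $\xi=\tau z=\kappa b/a$. With~\eqref{eq:interlace}, we find that for every $\xi\ge b/a$,
\[\Lambda_f-\Lambda_{\hat f}\le E(\xi):=(1-t)\log\frac{a\xi}b+(k-1)\log(1+\xi)-b\log\xi-\log\binom{k-1}b .\]
Direct substitution gives $E(b/a)=\Omega$.

\emph{Step 3: choosing $\xi$.} We have
\[\rho_k(t)-\rho_a(t)=(a-t)\log\frac{a-t}a-(k-t)\log\frac{k-t}k .\]
If $t\ge a/k$, take $\xi=(b-1+t)/(a-t)\ge b/a$, understood as a limit when $a=t=1$. Then
\begin{align*}
E(\xi)-\Omega+\rho_k(t)-\rho_a(t)
&=-(b-1+t)\log\frac{b-1+t}b-(k-t)\log\frac{k-t}k-c_k\\
&\le-(k+b-1)\log\frac{k+b-1}{k+b}-c_k=c_{k+b}-c_k,
\end{align*}
by the log-sum inequality. If $t\le a/k$, take $\xi=b/a$. The left side is then $\rho_k(t)-\rho_a(t)$, which is nondecreasing in $t$. At $t=a/k$ the two choices of $\xi$ agree, so the same bound holds.
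\end{proof}

The function $W$ is chosen to absorb the error in Lemma~\ref{lem:active}. The following calculation is in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:numeric}
For integers $a,b\ge1$, we have $W_k-W_a-W_b\ge\Omega+c_{k+b}-c_k$.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{lem:split}]
Suppose a block $C$ of rank $k$ splits into $A$ and $A'$, of ranks $a=x(A)$ and $b=x(A')$. Let $\pi'$ be the new partition. If $ab=0$, then every distribution in~\eqref{eq:dual} avoids the part of rank zero, and $\Phi$ is unchanged. So let $a,b\ge1$.

Fix $y>0$. In $g_\pi$, substitute $uy_j$ for the variables of $A$, $zy_j$ for those of $A'$, and $y_j$ for all others. The resulting polynomial $f(u,z)$ is Lorentzian of degree $k$. To see this, make the same substitution in $g$, but multiply the variables of each other block $C'$ by a new variable $s_{C'}$. Then $f$ is the coefficient of $\prod_{C'}s_{C'}^{k_{C'}}$.

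By definition, $\Lambda_f(a,b)\ge\Lambda_{g_\pi}(x)+\log y^x$, and the coefficient of $u^az^b$ in $f$ is $g_{\pi'}(y)$. Since $y$ was arbitrary, Lemma~\ref{lem:binomial} gives
\[\Lambda_{g_{\pi'}}(x)\ge\Lambda_{g_\pi}(x)-\Omega .\]
With Lemma~\ref{lem:numeric}, this proves the first claim.

Now let $g$ be stable, and name the parts so that the active element $i$ lies in $A$. Substitute $wy_i$ for its variable instead of $uy_i$. The resulting $f(w,u,z)$ is stable by the same argument, and it has degree at most one in $w$. With $t=x_i$, we have
\[\Lambda_f(t,a-t,b)\ge\Lambda_{g_\pi}(x)+\log y^x,\qquad \log g_{\pi'}(y)=\log\hat f(1,1)\ge\Lambda_{\hat f}(t,a-t).\]
Lemmas~\ref{lem:active} and~\ref{lem:numeric} give the second claim.
\end{proof}

\section{Rank $r>d$}\label{sec:large}

Let $(\alpha,x)$ be a solution of~\eqref{eq:rel} with finite value $V$. Following~\cite{Lad26}, replace $x$ by a maximizer of $\sum_j\alpha_j\log x_j$ over $P(\M)$. Put $\beta_j=\alpha_j/x_j$, with $0/0=0$. By first-order optimality, $x$ maximizes $\langle\beta,\cdot\rangle$ over $P(\M)$. Hence every set $U=\{j:\beta_j\ge c\}$ with $c>0$ has $x(U)=\rk(U)$. For $c=\max_j\beta_j$ this gives $c\rk(U)=\alpha(U)\le\rk(U)$, so we still have $\alpha\le x$.

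Call $j$ \emph{heavy} if $\beta_j\ge1/12$, and \emph{light} otherwise. Let $H$ and $L$ be the sets of heavy and light elements. Then $x_H\in P(\M|H)$ and $x_L\in P(\M/H)$.

Next replace every element by $N\ge r/\eps$ parallel copies with the same vector, and divide $x_j$ and $\alpha_j$ equally among them. The optimum and the properties above are unchanged. By the AM--GM inequality, $\Lambda_p(\alpha)$ grows by at least $d\log N$, so the value is still at least $V$. We now also have $\sum_jx_j^2\le\eps$.

By a \emph{light distribution} we mean a distribution $q_T\propto\lambda^T$, with $\lambda>0$, on the bases $T$ of $\M/H$, possibly conditioned on containing or avoiding some elements. We also write $q$ for its generating polynomial. Define
\[G_q(y)=\sum_{S\subseteq H,\ |S|=\rk(H)}\E_{T\sim q}\bigl[\det X_{S\cup T}\bigr]\,y^S .\]
Let $\widetilde G_q$ be the same sum taken over all $S\subseteq H$.

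\begin{lemma}\label{lem:lorentzian}
The polynomial $G_q$ and a homogenization of $\widetilde G_q$ are Lorentzian. If $q$ is a point mass, then $G_q$ is stable.
\end{lemma}

\begin{proof}
The polynomial $\sum_{S\subseteq[n]}p(\one_S)y^S=\prod_j(1+y_j)\cdot p\bigl(y/(1+y)\bigr)$ is stable, because $y\mapsto y/(1+y)$ preserves the upper half-plane. Let $\widetilde p(y_0,y)$ be its homogenization. The polynomial $w^Lq(1/w)$ is Lorentzian, since it comes from the dual matroid. Apply $\prod_{j\in L}(\partial_{y_j}+\partial_{w_j})$ to the product of these two polynomials, and set $y_L=w=0$. The result is a homogenization of $\widetilde G_q$, and $G_q$ is its coefficient of a power of $y_0$. If $q$ is a point mass, then $G_q$ arises from $\widetilde p$ by coefficient extraction alone.
\end{proof}

We now use states for the matroid $\M|H$ and the polynomial $g=G_q$. To choose the initial $q$, let $\lambda$ attain, within $\eps$, the infimum that defines the logarithmic capacity at $x_L$ of the basis generating polynomial of $\M/H$. Then
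\begin{equation}\label{eq:q}
q(y)\ge e^{-\eps}y^{x_L}\qquad\text{for all }y>0 .
\end{equation}

\begin{lemma}\label{lem:start}
For this $q$, the state with the single block $H$, the point $x_H$ and no active element has potential at least $V-13d/12-2\eps$.
\end{lemma}

\begin{proof}
Since $-\log(1-\beta)\ge\beta$, every element satisfies
\begin{equation}\label{eq:slack}
D_j:=x_j\log x_j-(x_j-\alpha_j)\log(x_j-\alpha_j)\ \ge\ \alpha_j\log x_j+x_j\beta_j(1-\beta_j).
\end{equation}

\emph{Light elements.} We use an inequality of Anari, Oveis Gharan and Vinzant~\cite[Corollary 7.2]{AOV21}. If $\Gamma(y,w)$ is multiaffine and completely log-concave and $\alpha\in[0,1]^L$, then
\[\prod_{j\in L}(\partial_{y_j}+\partial_{w_j})\,\Gamma\Big|_{y=w=0}\ \ge\ \Bigl(\frac{\alpha}{e^2}\Bigr)^{\alpha}\inf_{y,w>0}\frac{\Gamma(y,w)}{y^\alpha w^{1-\alpha}} .\]
Fix $y_H>0$ and take $\Gamma=q(1+y)\cdot w^Lp(y_H,1/w)$. Up to a positive constant, this arises from a product of Lorentzian polynomials by fixing some variables at positive values, so it is completely log-concave. The left side equals $f(y_H):=\E_{T\sim q}\,p(y_H,\one_T)$. By~\eqref{eq:q},
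\[\inf_{y>0}\frac{q(1+y)}{y^{\alpha_L}}\ge e^{-\eps}\prod_{j\in L}\inf_{y_j>0}\frac{(1+y_j)^{x_j}}{y_j^{\alpha_j}}=e^{-\eps}\prod_{j\in L}\frac{e^{D_j}}{\alpha_j^{\alpha_j}} .\]
For light $j$, the last term of~\eqref{eq:slack} is at least $11\alpha_j/12$. Therefore
\begin{equation}\label{eq:light}
\Lambda_f(\alpha_H)\ge\Lambda_p(\alpha)+\sum_{j\in L}(D_j-2\alpha_j)-\eps\ge\Lambda_p(\alpha)+\sum_{j\in L}\Bigl(\alpha_j\log x_j-\frac{13}{12}\alpha_j\Bigr)-\eps .
\end{equation}

\emph{Heavy elements.} We have
\[\widetilde G_q(y)=\prod_{j\in H}(1+y_j)\cdot f\Bigl(\frac y{1+y}\Bigr)\ge e^{\Lambda_f(\alpha_H)}\prod_{j\in H}y_j^{\alpha_j}(1+y_j)^{1-\alpha_j}.\]
Divide by $y^{x_H}$ and minimize over each $y_j$. This gives
\begin{align*}
\Lambda_{\widetilde G_q}(x_H)+\sum_{j\in H}x_j\log x_j
&\ge\Lambda_f(\alpha_H)+\sum_{j\in H}\bigl[D_j+(1-\alpha_j)\log(1-\alpha_j)-(1-x_j)\log(1-x_j)\bigr]\\
&\ge\Lambda_f(\alpha_H)+\sum_{j\in H}\bigl[D_j-\alpha_j+x_j-x_j^2\bigr].
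\end{align*}
Let $k=\rk(H)=x(H)$. For fixed $y>0$, apply Lemma~\ref{lem:binomial} to the homogenization of $\widetilde G_q(zy)$. Since all $c_j\le1$, we get $\Lambda_{G_q}(x_H)\ge\Lambda_{\widetilde G_q}(x_H)-(k-\omega_k)$. Also $W_k\le\omega_k+k/12$. Hence
\[\Phi\ge\Lambda_f(\alpha_H)+\sum_{j\in H}\Bigl[D_j-\alpha_j-\frac{x_j}{12}\Bigr]-\eps .\]
For heavy $j$, the last term of~\eqref{eq:slack} is at least $(x_j-\alpha_j)/12$. So each summand is at least $\alpha_j\log x_j-13\alpha_j/12$. Combine this with~\eqref{eq:light} and $\sum_j\alpha_j=d$.
\end{proof}

Corollary~\ref{cor:round} needs a stable polynomial, so we first turn $q$ into a point mass. There is no active element during this stage.

\begin{lemma}\label{lem:lightmove}
Suppose there is no tight set, and $j\in L$ has probability $s_0\in(0,1)$ under $q$. Without decreasing $\Phi$, one can change $q$ and $x$ so that either $j$ has probability $0$ or $1$, or there is a tight set.
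\end{lemma}

\begin{proof}
Let $q^1,q^0$ be $q$ conditioned on $j\in T$ and on $j\notin T$. Then $q^{(s)}=sq^1+(1-s)q^0$ is a light distribution for every $s\in[0,1]$, since only $\lambda_j$ changes. Put $g^b=(G_{q^b})_\pi$ for $b\in\{0,1\}$, so that $g_\pi=s_0g^1+(1-s_0)g^0$.

Let $S$ follow an optimal distribution in~\eqref{eq:dual}. Given $S$, draw a bit that equals $1$ with probability $s_0g^1_S/(g_\pi)_S$. Let $t$ be the probability that the bit is $1$, and let $x^b$ be the mean of $\one_S$ given that the bit is $b$. The chain rule for entropy gives
\[\Lambda_{g_\pi}(x)\le t\Lambda_{g^1}(x^1)+(1-t)\Lambda_{g^0}(x^0)-\KL(t\|s_0),\]
where a term of weight zero is omitted. If $t\in\{0,1\}$, replace $q$ by $q^t$.

Otherwise put $x(s)=sx^1+(1-s)x^0$. By the AM--GM inequality,
\[\Lambda_{sg^1+(1-s)g^0}(x(s))\ge s\Lambda_{g^1}(x^1)+(1-s)\Lambda_{g^0}(x^0).\]
So the potential at $(q^{(s)},x(s))$ is at least a convex function $\ell(s)$, and $\ell(t)$ is at least the current potential. Move to the better endpoint of $\{s\in[0,1]:x(s)\in P(\M_\pi)\}$.
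\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The case $r=d$ is Theorem~\ref{thm:small}. For $r>d$, start from the state of Lemma~\ref{lem:start}, with $V=\REL$. While $q$ is not a point mass, split if there is a tight set, and otherwise apply Lemma~\ref{lem:lightmove}. Keep the same $j$ until its probability is $0$ or $1$. By Lemma~\ref{lem:lorentzian} and the first part of Lemma~\ref{lem:split}, the potential does not decrease.

After $O(n)$ steps, $q$ is supported on one basis $T$ of $\M/H$, and $G_q$ is stable. Corollary~\ref{cor:round} then gives a basis $S$ of $\M|H$ with
\[\log\det X_{S\cup T}\ge\REL-13d/12-2\eps .\]
The set $S\cup T$ is a basis of $\M$.
\end{proof}

\begin{remark}\label{rem:linear}
If $\M$ is represented by given vectors $u_j\in\Q^r$, known tools already give the factor $e^{m+\eps}$. Choose $q(y)\propto\det(\sum_j\lambda_jy_ju_ju_j^\top)$ to satisfy~\eqref{eq:q} on the whole ground set. Anari and Oveis Gharan~\cite{AO17} proved that multiaffine stable $f,g$ satisfy
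\[\sum_Sf_Sg_S\ge\alpha^\alpha(1-\alpha)^{1-\alpha}e^{\Lambda_f(\alpha)+\Lambda_g(\alpha)}.\]
Applied to $p$ and $q(1+y)$, together with~\eqref{eq:slack}, this gives $\log\E_{B\sim q}\,p(\one_B)\ge V-m-\eps$. Conditional expectations, estimated by~\cite{CL26} as in~\cite{BLSX26,Lad26}, then find a basis. By Theorem~\ref{thm:hard}, the base $e$ is optimal for this class.
\end{remark}

\section{Hardness of Approximation}\label{sec:hard}

Fix $\delta\in(0,1/2]$. In this section, constants may depend on $\delta$. We start from the following form of Feige's theorem~\cite{Fei98}. Appendix~\ref{app:omitted} includes a proof.

\begin{lemma}\label{lem:feige}
There are constants $k$ and $\Delta$ for which the following problem is NP-hard. We are given a family $\F$ of $k$-element subsets of $U$, with each point in at most $\Delta$ sets. With $K=|U|/k$, distinguish between these cases:
\begin{enumerate}
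\item some $K$ sets partition $U$;
\item every subfamily $\mathcal C$ leaves at least an $e^{-|\mathcal C|/K}-\delta^4$ fraction of $U$ uncovered.
\end{enumerate}
\end{lemma}

Let $N$ be a large constant, and put $d=|U|N$ and $D=kN$. Index the coordinates by $U\times[N]$. For $A\in\F$, let $E_A$ be the $D$-dimensional subspace with coordinates $A\times[N]$. Our instance will contain one orthonormal basis of each $E_A$. We first analyze a fixed selection from random bases.

\begin{lemma}\label{lem:random}
Suppose $\F$ is in the second case. Let $0\le s_A\le D$ be integers with sum $d$. Let $\Pi_A$ be independent orthogonal projections onto uniformly random $s_A$-dimensional subspaces of $E_A$. Then
\[\frac1d\log\E\det\Bigl(\delta^3I+\sum_A\Pi_A\Bigr)\le-1+5\delta+\frac{\Delta\log(D+1)}D .\]
\end{lemma}

\begin{proof}
Discard the sets with $s_A=0$. Expand the determinant of the sum into products of minors of the summands. By invariance under sign changes, a nonprincipal minor of $\Pi_A$ has mean zero. By invariance under permutations, a principal minor of order $j$ inside $E_A$ has mean $\binom{s_A}j/\binom Dj$. So the expectation equals
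\[\sum_{(J_A)}\delta^{3(d-\sum_A|J_A|)}\prod_A\binom{s_A}{|J_A|}\Big/\binom D{|J_A|},\]
where the sum is over families of disjoint sets $J_A\subseteq A\times[N]$.

For $x=s/D$, $0<\lambda<1$ and $j\le s$, we have
\[\binom sj\Big/\binom Dj=\binom{D-j}{s-j}\Big/\binom Ds\le(D+1)\,\lambda^j\,e^{D\KL(x\|\lambda)}.\]
Here we used $\binom{D-j}{s-j}\lambda^{s-j}(1-\lambda)^{D-s}\le1$ and $\binom Dsx^s(1-x)^{D-s}\ge1/(D+1)$. Put $x_A=s_A/D$, so that $\sum_Ax_A=K$. Since $|\F|\le\Delta K$, for any $\lambda_A\in(0,1)$ the quantity in the lemma is at most
\begin{equation}\label{eq:firstmoment}
\frac1K\sum_A\KL(x_A\|\lambda_A)+\E_{u\in U}\log\Bigl(\delta^3+\sum_{A\ni u}\lambda_A\Bigr)+\frac{\Delta\log(D+1)}D .
\end{equation}

Choose $\mu_A=x_A/(1-x_A+\delta)$ and $\lambda_A=\delta^2\mu_A\le\delta$. Dropping the subscript,
\[\KL(x\|\lambda)+\log(1+\mu)+x\log\delta^2=\Bigl[\log(1+\delta)+(1-x)\log\frac{1-x}{1-x+\delta}\Bigr]-(1-x)\log(1-\lambda).\]
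The bracket is convex in $x$, vanishes at $0$, and is at most $\delta$ at $1$. So it is at most $\delta x$. The last term is at most $2(1-x)\lambda\le\delta x$. With $Z_u=\sum_{A\ni u}\mu_A$, the first two terms of~\eqref{eq:firstmoment} therefore sum to at most
\begin{equation}\label{eq:poisson}
\E_u\log(\delta+Z_u)-\frac1K\sum_A\log(1+\mu_A)+2\delta .
\end{equation}

For $t>0$, put $\psi(t)=\frac1K\sum_A(1-e^{-t\mu_A})$. Form a subfamily by including each $A$ independently with probability $1-e^{-t\mu_A}$. It leaves $u$ uncovered with probability $e^{-tZ_u}$. The hypothesis and Jensen's inequality give $\E_ue^{-tZ_u}\ge e^{-\psi(t)}-\delta^4$. Also $\E_uZ_u=\frac1K\sum_A\mu_A\le1/\delta$, so $\E_ue^{-tZ_u}\ge1-t/\delta$. Together these give $\E_ue^{-tZ_u}\ge e^{-\psi(t)}-\sqrt{\delta^3t}$. By the tangent line inequality for the exponential function,
\[\E_ue^{-t(\delta+Z_u)}\ge e^{-t}\bigl(1+(1-\delta)t-\psi(t)\bigr)-e^{-\delta t}\sqrt{\delta^3t}.\]
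Now use $\log z=\int_0^\infty(e^{-t}-e^{-tz})\,dt/t$ twice:
\[\E_u\log(\delta+Z_u)\le\int_0^\infty e^{-t}\psi(t)\frac{dt}t-(1-\delta)+\sqrt\pi\,\delta=\frac1K\sum_A\log(1+\mu_A)-1+(1+\sqrt\pi)\delta .\]
Thus~\eqref{eq:poisson} is at most $-1+5\delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
We replace the random bases by constantly many fixed matrices. Choose a polynomial $P$, of degree $\ell$, that is within $\delta$ of $\log(\delta^3+z)$ on $[0,\Delta]$. The intersection graph of $\F$ has bounded degree. Color it greedily with a constant number $\chi$ of colors, so that distinct sets within distance $\ell$ receive different colors. Order the points of each set, which identifies $E_A$ with $\mathbb R^D$. Given $O_1,\dots,O_\chi\in SO(D)$, the vectors of the instance are, for each $A$ of color $c$, the columns of $O_c$ placed in $E_A$. In the first case of Lemma~\ref{lem:feige}, these vectors contain an orthonormal basis.

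Consider any set $S$ of $d$ vectors. Then $X_S=\sum_A\Pi_A$, where $\Pi_A$ projects onto the span of the vectors chosen from $E_A$. The spectrum of $X_S$ lies in $[0,\Delta]$. Apart from its constant term, $\tr P(X_S)$ is a linear combination of traces
\[\tr(\Pi_{A_1}\cdots\Pi_{A_j}),\qquad 1\le j\le\ell,\]
in which consecutive sets intersect. The absolute values of the coefficients sum to at most $CK$, for a constant $C$ independent of $N$.

Each such trace is a function of $(O_1,\dots,O_\chi)$. It is determined by the colors, the intersection pattern of the ordered sets, and the chosen columns. So at most $C'2^{\ell D}$ functions can occur over all instances and all $S$, with $C'$ independent of $N$. Each is $2\ell\sqrt D$-Lipschitz in the Hilbert--Schmidt metric.

Under Haar measure on $SO(D)^\chi$, an $L$-Lipschitz function deviates from its mean by $\tau$ or more with probability at most $2\exp(-(D-2)\tau^2/(24L^2))$~\cite[Theorem 5.17]{Mec19}. For $\tau=\delta D/C$ this probability is $e^{-\Omega(D^2)}$. Hence, for large $N$, there are matrices for which all these functions differ from their means by less than $\delta D/C$. Rational matrices are dense in $SO(D)$, so we may take them rational. They do not depend on $\F$, and the reduction runs in deterministic polynomial time.

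Distinct sets in one trace have distinct colors. So the mean of each trace equals its mean for the independent projections of Lemma~\ref{lem:random} with the same ranks. Let $Y$ be the sum of those projections. In the second case, for $N$ large,
\[\log\det X_S\le\tr P(X_S)+\delta d\le\E\tr P(Y)+2\delta d\le\log\E\det(\delta^3I+Y)+3\delta d\le(-1+9\delta)d .\]
Taking $\delta\le\eps/9$ completes the proof.
\end{proof}

\appendix

\section{Omitted Proofs}\label{app:omitted}

\begin{proof}[Proof of Lemma~\ref{lem:numeric}]
We must show that $c_{k+b}-c_k\le\frac1{12}\bigl(\frac1a+\frac1b-\frac1k\bigr)$. For $k=2$, the left side is $\log(9/8)\le1/8$, and the right side is $1/8$. For $k=3$, the left side is at most $c_5-c_3=\log(625/576)<7/72$, and the right side is $7/72$.

Let $k\ge4$ and $\beta=b/k$. The derivative of $(z-1)\log\frac z{z-1}$ is $\sum_{j\ge2}z^{-j}/j\le1/(2z(z-1))$. Integrating from $k$ to $k+b$ gives
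\[c_{k+b}-c_k\le\frac12\log\Bigl(1+\frac b{(k+b)(k-1)}\Bigr)\le\frac{2\beta}{3k(1+\beta)} .\]
It remains to check that $\frac{8\beta}{1+\beta}\le\frac1{\beta(1-\beta)}-1$. This is equivalent to $8\beta^2-9\beta^3\le1$. The maximum of the left side on $[0,1]$ is $2048/2187$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:feige}]
We reduce from Label Cover in its regular form~\cite{Raz98,Fei98}. An instance is a simple biregular bipartite graph with a map $\pi_{vw}:\Sigma\to\Sigma'$ on each edge $vw$. A labeling satisfies $vw$ if $\pi_{vw}$ sends the label of $v$ to that of $w$. For every $\eta>0$, with degrees and alphabets depending only on $\eta$, it is NP-hard to decide whether all edges can be satisfied or at most an $\eta$ fraction.

Let $K$ be the number of left vertices, and let $T$ be a constant. The points of $U$ are the tuples $(w,v_1,\dots,v_T,z)$, where $w$ is a right vertex, the $v_j$ are neighbors of $w$, and $z\in[T]^{\Sigma'}$. There is one set for each left vertex $v$ and label $\sigma\in\Sigma$. It contains the points for which some $j$ has $v_j=v$ and $z_{\pi_{vw}(\sigma)}=j$. By regularity, every set has size $|U|/K$. This size and the number of sets through a point are bounded by constants. A labeling that satisfies all edges gives $K$ sets that cover $U$, and hence partition it.

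Suppose that at most an $\eta$ fraction of the edges can be satisfied. A subfamily $\mathcal C$ gives a list $L_v$ of labels for each $v$. Fix a constant $\ell$. Call $(w,v_1,\dots,v_T)$ \emph{bad} if, at two different positions, the lists have size at most $\ell$ and contain labels with the same image in $\Sigma'$. At most a $T^2\ell^2\eta$ fraction of tuples are bad. Otherwise, label each $v$ at random from its list, and label each $w$ by the image of the label of a random neighbor. This satisfies more than an $\eta$ fraction of the edges in expectation.

For a tuple put $Q=(1-1/T)^{\sum_j|L_{v_j}|}$. If the tuple is not bad and all its lists have size at most $\ell$, then at least a $Q$ fraction of its points are uncovered. If some list is longer than $\ell$, then $Q\le(1-1/T)^\ell$. By Jensen's inequality, the uncovered fraction of $U$ is at least
\[(1-1/T)^{T|\mathcal C|/K}-(1-1/T)^\ell-T^2\ell^2\eta .\]
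As $T\to\infty$, the function $(1-1/T)^{T\psi}$ tends to $e^{-\psi}$ uniformly on $\psi\ge0$. Choose $T$ large, then $\ell$ large, and then $\eta$ small.
\end{proof}

\section{Polynomial-Time Implementation}\label{app:impl}

Here ``polynomial'' refers to the input length and $1/\eps$. We treat both ranges of $r$ together, with $L=\emptyset$ and $g=p$ when $r\le d$.

\textbf{Counting and sampling.} We use the following result of Chen and Liu~\cite[Theorem 1.6]{CL26}. Let $\mu,\nu$ be nonnegative weights on the subsets of $[n]$ whose generating polynomials are log-concave. Suppose we have evaluation oracles, one set in each support, and a bound $\mathcal R$ on the ratio between any two positive values of either weight. Then $\sum_S\mu(S)\nu([n]\setminus S)$ has a fully polynomial randomized approximation scheme, with running time polynomial also in $\log\mathcal R$.

For a state and a vector $\theta$ with polynomially bounded entries, let $\mu_\theta$ be the distribution on sets $S\cup T$ proportional to
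\[p(\one_{S\cup T})\cdot q_T\,e^{\theta(S)}\prod_C\one\bigl[|S\cap C|=k_C\bigr].\]
On sets of size $r$, the first factor has a Lorentzian generating polynomial, by the proof of Lemma~\ref{lem:lorentzian}. The rest is a product weight on the bases of a matroid, and so is its complement. Conditioning on elements preserves this form, and matroid intersection decides whether the support is empty. So we can estimate $g_\pi(e^\theta)$. By self-reducibility, we can also sample from $\mu_\theta$ and its conditionals, with inverse-polynomial error in total variation and with outputs in the support. The same applies to $q$ itself.

\textbf{Computing capacities.} Put $\psi_x(\theta)=\log g_\pi(e^\theta)-\langle\theta,x\rangle$. Let $\mathcal N$ be the Newton polytope of $g_\pi$, and let $\Gamma$ bound the absolute logarithms of its positive coefficients. The next bound is a special case of~\cite{SV19}.

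\begin{lemma}\label{lem:radius}
Let $0<\delta_0<1$ and $R=n(n+2\Gamma+\log(1/\delta_0))$. For $x\in\mathcal N$,
\[\min_{\|\theta\|_\infty\le R}\psi_x(\theta)\le\Lambda_{g_\pi}(x)+\delta_0 .\]
Consequently, $|\Lambda_{g_\pi}(x)-\Lambda_{g_\pi}(x')|\le R\|x-x'\|_1+\delta_0$ for $x,x'\in\mathcal N$.
\end{lemma}

\begin{proof}
The polytope $\mathcal N$ is an intersection of two matroid base polytopes. So it is defined by inequalities with normals $a_j\in\{0,\pm1\}^n$, whose slacks $\sigma_j$ are integers at the vertices. Given $\theta$, let $S^*$ be a vertex maximizing $\theta(S)$. Write $\theta=\sum_j\beta_ja_j$ with $\beta\ge0$, using at most $n$ inequalities that are tight at $S^*$. Then
\[\psi_x(\theta)=\log\sum_S(g_\pi)_S\,e^{-\sum_j\beta_j\sigma_j(S)}+\sum_j\beta_j\sigma_j(x).\]
Replace each $\beta_j$ by $\min\{\beta_j,R/n\}$. The last sum does not increase. The sum inside the logarithm increases by at most $2^ne^{\Gamma-R/n}\le\delta_0\,(g_\pi)_{S^*}$.
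\end{proof}

Take $\delta_0$ exponentially small, so that $R$ is polynomial. The function $\psi_x$ is convex, with gradient $\E_{\mu_\theta}\one_S-x$ and Hessian at most $nI$. For any inverse-polynomial $\delta$, projected stochastic gradient descent on $[-R,R]^n$ finds $\theta$ with $\psi_x(\theta)\le\Lambda_{g_\pi}(x)+\delta$, with high probability. So $\Phi$ can be estimated to inverse-polynomial accuracy. The mean $\tilde x=\E_{\mu_\theta}\one_S$ satisfies $\|\tilde x-x\|_2^2\le2n\delta$, and $\mu_\theta$ is optimal in~\eqref{eq:dual} at $\tilde x$.

\textbf{Initialization.} Since $p$ can be evaluated exactly, Lemma~\ref{lem:radius} lets us compute $\Lambda_p$ to any precision. The ellipsoid method~\cite{GLS88} then finds a feasible rational solution of~\eqref{eq:rel} with value at least $\REL-\eps$. For $r>d$, the rebalanced $x$ can be computed exactly~\cite[Lemma 6.3]{Lad26}. The weights $\lambda$ in~\eqref{eq:q} are found by the same gradient descent.

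\textbf{Iterations.} We keep a rational point $x\in\mathcal N\cap P(\M_\pi)$. The functions $z\log z$ and $\rho_k$ are H\"older continuous of order $1/2$ on $[0,1]$, uniformly in $k$. By Lemma~\ref{lem:radius}, we can therefore fix an inverse-polynomial $\eta$ such that moving $x$ by $O(n\eta)$ in $\ell_1$ norm within $\mathcal N$ changes $\Phi$ by $O(\eps/n)$. Submodular minimization finds the least slack $\rk_{\M_C}(U)-x(U)$ over the nonempty proper subsets $U$ of the blocks. There are two cases.

\emph{Some set $U$ has slack at most $\eta$.} The polytope $\mathcal N\cap P(\M_\pi)$ is the intersection of $P(\M_\pi)$ with the base polytope of the support matroid of $g$. Matroid intersection provides an oracle for the latter matroid. Write $x$ as a convex combination of at most $n+1$ common bases~\cite{GLS88}. Slacks of bases are integers, so the bases at which $U$ is not tight have total weight at most $\eta$. Discard them, renormalize, and round the weights to multiples of $1/\lceil n/\eta\rceil$ with sum one. This moves $x$ by $O(n\eta)$, keeps its bit length polynomial, and makes $U$ tight. Split along $U$.

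\emph{All slacks exceed $\eta$.} Compute $\theta$ with $\delta$ so small that $\|\tilde x-x\|_1\le\eta/4$. Apply Lemma~\ref{lem:move} or Lemma~\ref{lem:lightmove} at $\tilde x$, with the distribution $\mu_\theta$. The relevant event is $i\in S$ or $j\in T$, and we call its probability $t$. If $t\in\{0,1\}$, which can happen only in Lemma~\ref{lem:lightmove}, condition $q$ accordingly.

Otherwise, estimate the conditional means $x^0,x^1$ within $\eta/4$ in $\ell_1$ norm by averages $\hat x^0,\hat x^1$ of samples. Put $\hat x(s)=s\hat x^1+(1-s)\hat x^0$. This point lies in the appropriate Newton polytope and has the correct block sums. Moreover, $\hat x(t)\in P(\M_\pi)$. The potential at $\hat x(s)$ is at least $\ell(s)-O(\eps/n)$, where $\ell$ is the convex function in the proof of the lemma. Compute both endpoints of $\{s\in[0,1]:\hat x(s)\in P(\M_\pi)\}$, estimate the potential at each, and move to the better one. By convexity, this loses $O(\eps/n)$.

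In Lemma~\ref{lem:lightmove} we also need the weight $\lambda_j$ that gives $j$ probability $s$. We estimate it to relative error $\eps/n$, which changes $\Phi$ by $O(\eps/n)$. The endpoint $s$ has polynomially bounded denominator, and the other undetermined light elements still have their initial weights. So $\Gamma$ remains polynomial.

There are $O(n)$ iterations, each losing $O(\eps/n)$. We run each randomized subroutine with a sufficiently small inverse-polynomial failure probability. Rescaling $\eps$ completes the proofs of Theorems~\ref{thm:main} and~\ref{thm:small}.

\end{document}
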